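\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\mult}{mult}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\jf}{\mathfrak{j}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\Jf}{\mathfrak{J}}
\newcommand{\Kf}{\mathfrak{K}}
\newcommand{\Lf}{\mathfrak{L}}
\newcommand{\Vb}{\overline{V}}
\newcommand{\err}{\operatorname{err}}

\newtheorem{theorem}{Theorem}[section]
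\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
We show that every reduced quasi-excellent scheme has a normal projective birational model, isomorphic to it over the regular locus, whose multiplicities above the points of codimension $n$ are bounded by an explicit constant depending only on $n$. The model is regular above the points of codimension at most three. Nothing is assumed about the dimension, the residue characteristics, or the degree of imperfection of the residue fields. The proof combines a local form of Albanese's projection method with an inequality of Lech type for Rees algebras. Points with inseparable residue field are handled by a statement of Freiman type for field extensions.
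\end{abstract}
\title{Bounded multiplicities in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Haution proved in \cite[Theorem~2.1]{Hau} that a reduced quasi-excellent scheme $X$ can be modified, inside its singular locus, so as to become regular above all points of codimension at most two. His theorem says nothing about the singularities lying above the other points. In this paper we control all of them at once. We construct in Theorem~\ref{th:main} a projective birational morphism $\widetilde{X}\to X$ which has Haution's properties, and such that, for every $n$, the points of $\widetilde{X}$ lying above a point of codimension $n$ have multiplicity at most $2^{4n^3}$.\\

Let us compare this with what is known. Quasi-excellent $\Qq$-schemes can be resolved \cite{Hir,Tem}, and so can quasi-excellent schemes of dimension three \cite{CP19}. By Temkin's localisation argument \cite{Tem}, the latter result allows one to replace two by three in Haution's theorem. We include this in our statement, without claiming it as new. Perry and Schreieder treat varieties in large characteristic \cite{PS}. In December 2026, Bhatt and Koll\'ar made public a resolution theorem, with an anonymous exposition, for quasi-excellent schemes whose residue fields $\kappa$ of characteristic $p>0$ are $F$-finite, that is, satisfy $[\kappa:\kappa^p]<\infty$. We know this announcement through the account in \cite[\S1]{CD}, and we do not use it. Where it applies, it is stronger than our theorem. Its hypothesis excludes, for instance, the varieties over $\Ff_p(t_1,t_2,\dots)((u))$ and the complete local rings with residue field $\Ff_p(t_1,t_2,\dots)$. For arbitrary quasi-excellent schemes, we know of no earlier bound for the multiplicities of a birational model, already above codimension four.

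The optimal statement would have $1$ in place of $2^{4n^3}$. This is Grothendieck's resolution conjecture \cite[(7.9.6)]{EGA} in a strong form. We do not prove it, and we have not tried to optimise the constant.

The idea of lowering multiplicities by projecting repeatedly from singular points is due to Albanese \cite{Alb}; see \cite[\S12]{Abh} and \cite[Chapter~2]{Kol}. It shows that a projective variety of dimension $n$ over an algebraically closed field is birational to one with multiplicities at most $n!$, with no control on the birational map. Its link with Lech's inequality \cite{Lec} is visible in Mumford's study of stability \cite{Mum}. In our situation there are two obstacles. There is no projective degree forcing the procedure to stop, and the points from which we project may have highly inseparable residue fields.\\

After fixing notation in Section~\ref{sect:conventions}, we state the main theorem in Section~\ref{sect:main}, and reduce it to a local statement (Proposition~\ref{prop:local}).

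In Section~\ref{sect:growth} we deal with inseparability. We bound from below the number of independent polynomials on an infinitesimal neighbourhood of a closed point. A valuation turns the question into one on sumsets in a finite abelian group (compare \cite{BCZ}), to which Ruzsa's covering argument \cite{Ruz} applies.

In Section~\ref{sect:lech} we prove the inequality which replaces the positivity of the degree. It bounds the colength of a power of an ideal in a Rees algebra, with a constant that does not see the singularities in the closed fibre. The model for it is the asymptotic Lech inequality for isolated singularities \cite{HMQS,CL}.

In Section~\ref{sect:albanese} we run Albanese's procedure, and prove that it stops by comparing the two estimates.

\section{Terminology and conventions}
\label{sect:conventions}

\subsection{Schemes}
Schemes are assumed noetherian and separated. The codimension of a point is the dimension of its local ring. Projective morphisms are those of \cite[II, \S5.5]{EGA}; they are stable under composition. The completed local rings of a normal quasi-excellent scheme are normal domains, so such a scheme is universally catenary, hence excellent.

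If $U$ is open in $W$, a blow-up of $W$ is \emph{$U$-admissible} when its centre does not meet $U$. A composite of $U$-admissible blow-ups is a $U$-admissible blow-up \cite[Tag 080B]{Stacks}.

\subsection{Multiplicities}
We write $\mult O$ for the Hilbert--Samuel multiplicity of a noetherian local ring $(O,\mf)$. Its \emph{Hilbert function} is $j\mapsto\dim\mf^j/\mf^{j+1}$. We use the following standard facts.
\begin{enumerate}[label=(M\arabic*),ref=(M\arabic*)]
\item\label{M:nagata} Let $O$ be an excellent local domain. Then $\mult O=1$ if and only if $O$ is regular, and $\mult O_{\pfr}\le\mult O$ for every prime $\pfr$ \cite[(40.6), (40.1)]{Nag}. The local rings of the normalisation of $O$ have multiplicity at most $\mult O$, by the projection formula for multiplicities.
\item\label{M:flat} A flat local morphism with regular closed fibre preserves the multiplicity.
\item\label{M:strata} By generic freeness, an excellent scheme $Y$ is a finite union of connected regular locally closed subschemes along which it is normally flat. On such a stratum the multiplicity of $Y$ is constant, and the Hilbert function of $\Oc_{Y,y}$ depends only on the codimension of $y$ in the stratum \cite[Chapter~II]{Hir}, \cite{Ben}. Thus the multiplicity is a constructible function, and only finitely many Hilbert functions occur when $\dim Y<\infty$.
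\end{enumerate}

\subsection{Known resolution theorems}
Let $W$ be an integral excellent scheme with regular locus $U$.
\begin{enumerate}[label=(R\arabic*),ref=(R\arabic*)]
\item\label{R:zero} If $W$ is a $\Qq$-scheme, then some $U$-admissible blow-up of $W$ is regular \cite[Theorem~1.1]{Tem}.
\item\label{R:three} If $\dim W\le3$, there is a proper birational morphism $W'\to W$ with $W'$ regular, which is an isomorphism over $U$ \cite[Theorem~1.1]{CP19}.
\item\label{R:princ} If $W$ is regular of dimension $\le3$, then every non-zero coherent ideal becomes invertible after a sequence of blow-ups along regular centres lying over its zero locus \cite[Proposition~4.4]{CP08}, \cite[\S4.1]{CP19}.
\end{enumerate}

\subsection{Products and sums}
If $V,V'$ are submodules of an algebra, then $VV'$ is the submodule generated by the products $vv'$. This defines $V^j$, and $V^j\subset V^{j+1}$ when $1\in V$. If $\Sigma$ is a subset of an abelian group, then $j\Sigma$ is the set of sums of $j$ elements of $\Sigma$, and $\langle\Sigma\rangle$ is the subgroup generated by $\Sigma$.

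\subsection{Staircases}
A \emph{staircase} is a subset $\Delta\subset\Nn^s$ such that $\alpha+\beta\in\Delta$ implies $\alpha\in\Delta$, for $\alpha,\beta\in\Nn^s$. Its Hilbert function $h(j)$ counts the $\alpha\in\Delta$ with $|\alpha|=j$.

\begin{lemma}
\label{lemm:stair}
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item\label{stair:mac} For a staircase in $\Nn^s$, we have $(j+1)h(j+1)\le(j+s)h(j)$.
\item\label{stair:box} Let $O$ be a noetherian local ring of dimension $c$. There is an integer $k_0$ such that, for $k\ge k_0$, any staircase having the Hilbert function of $O$ contains at most $2k^c\mult O$ elements whose coordinates are all $<k$.
\item\label{stair:low} Let $(O,\mf)$ be a noetherian local ring of dimension $n\geq1$, and $e_0,q$ positive integers with $\mult O\ge e_0$ and $q\ge2e_0$. Then $\len(O/\mf^q)\ge e_0(q/2)^n/n!$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{stair:mac} The left hand side is the sum of the numbers $\beta_l$, for $\beta\in\Delta$ with $|\beta|=j+1$ and $1\le l\le s$. Lowering the $l$-th coordinate by one, we see that it is at most the sum of the numbers $\alpha_l+1$, for $\alpha\in\Delta$ with $|\alpha|=j$ and $1\le l\le s$.

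\ref{stair:box} Such a staircase involves exactly $h(1)$ coordinates, and we may discard the others. Staircases with the same Hilbert function form an antichain, so there are finitely many of them \cite[Theorem~1.1]{Mac}. Each is a finite disjoint union of translates of coordinate orthants. Exactly $\mult O$ of these orthants have dimension $c$, and the others have smaller dimension. The statement follows.

\ref{stair:low} After extending the residue field, $G=\gr_{\mf}O$ is finite of rank $\mult O$ over a polynomial ring $P$ generated by $n$ linear forms. The subspaces of $G\otimes_P\Frac P$ spanned by $G_{\le j}$ increase strictly with $j$ until they fill the whole algebra. So $G$ contains $e_0$ homogeneous elements of degree $<e_0$ which are linearly independent over $P$. Hence $\len(O/\mf^q)\ge e_0\binom{q-e_0+n}{n}\ge e_0(q/2)^n/n!$.
\end{proof}

\section{Bounding the multiplicities}
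\label{sect:main}

\begin{theorem}
\label{th:main}
For every reduced quasi-excellent scheme $X$, there is a projective birational morphism $f\colon\widetilde{X}\to X$, with $\widetilde{X}$ normal, such that:
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item The morphism $f$ is an isomorphism over the regular locus of $X$.
\item If $x\in\widetilde{X}$ and $f(x)$ has codimension $\le3$ or residue characteristic zero, then $\Oc_{\widetilde{X},x}$ is regular.
\item If $x\in\widetilde{X}$ and $f(x)$ has codimension $n$, then $\mult\Oc_{\widetilde{X},x}\le2^{4n^3}$.
\end{enumerate}
\end{theorem}

The main step is the next statement, which will be proved in Section~\ref{sect:albanese}.

\begin{proposition}
\label{prop:local}
Let $R$ be an excellent normal local ring of dimension $n\ge4$, with residue field of positive characteristic. Let $W\to\Spec R$ be a projective birational morphism, with $W$ integral and of multiplicity $\le e$ at every point outside of the closed fibre. Then there is a blow-up of $W$, with centre supported in the closed fibre, which has multiplicity $\le2^{8n^2}e$ at every point.
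\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For a point $s$ of codimension $n$, we set $\mu(s)=1$ if $n\le3$ or if $s$ has residue characteristic zero, and $\mu(s)=2^{4n^3}$ otherwise. The function $\mu$ does not decrease under specialisation.

The normalisation of $X$ is finite, and is an isomorphism over the regular locus. The value of $\mu$ at one of its points is at most the value at the image in $X$. We may therefore assume that $X$ is normal and integral. By \ref{M:nagata}, it suffices to find a projective birational morphism $Y\to X$, with $Y$ integral, which is an isomorphism over the regular locus $U_0$, and such that
\begin{equation}
\label{eq:good}
\mult\Oc_{Y,y}\le\mu(s)\quad\text{for every $y\in Y$ above $s$}
\end{equation}
for every $s\in X$. Indeed we then take for $\widetilde{X}$ the normalisation of $Y$.

Consider the open subsets $U\supset U_0$ for which there is such a morphism $Y\to X$ satisfying \eqref{eq:good} for all $s\in U$. The subset $U_0$ is one of them. Choose a maximal $U$, with a corresponding $Y$, and assume that $U\ne X$. Let $s$ be a generic point of $X-U$, let $n$ be its codimension, and put $R=\Oc_{X,s}$ and $W=Y\times_X\Spec R$. The points of $\Spec R$ other than $s$ belong to $U$.

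We claim that some blow-up $W'\to W$, with centre supported in the closed fibre, has multiplicity $\le\mu(s)$ everywhere. If $\mu(s)=1$, then $W$ is regular outside of the closed fibre, and we use \ref{R:zero} or Lemma~\ref{lemm:three} below. Otherwise we apply Proposition~\ref{prop:local} with $e=2^{4(n-1)^3}$, noting that $4(n-1)^3+8n^2\le4n^3$ for $n\ge4$.

Let $Y'$ be the blow-up of $Y$ along the scheme theoretic image of the centre. It coincides with $Y$ above $U$, and $Y'\times_X\Spec R=W'$. By \ref{M:strata}, the points of $Y'$ of multiplicity $>\mu(s)$ have constructible image in $X$, and this image does not contain $s$. So we can find a dense open subset $\Omega$ of $\overline{\{s\}}$ which avoids both this image and the other components of $X-U$. Then $U\cup\Omega$ is open, and $Y'$ satisfies \eqref{eq:good} above it. This contradicts the maximality of $U$.
\end{proof}

The next lemma is a formal consequence of the results of Cossart and Piltant; see \cite{KW} for related arguments.

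\begin{lemma}
\label{lemm:three}
Let $W$ be an integral excellent scheme of dimension $\le3$, with regular locus $U$. Then some $U$-admissible blow-up of $W$ is regular.
\end{lemma}
\begin{proof}
Let $W'\to W$ be as in \ref{R:three}. By \cite[Tag 081T]{Stacks}, it is dominated by a $U$-admissible blow-up $W_1\to W$, say along the ideal $\mathcal{I}$. By \ref{R:princ}, there is a $U$-admissible blow-up $W''\to W'$, along an ideal $\mathcal{K}$, such that $W''$ is regular and $\mathcal{I}\Oc_{W''}$ is invertible. Then $W''\to W'$ factors through $W_1$. By the universal property, $W''$ and the blow-up of $W_1$ along $\mathcal{K}\Oc_{W_1}$ dominate each other, hence are isomorphic.
\end{proof}

\begin{remark}
The induction may be started from any projective birational morphism $Y\to X$ with $Y$ integral and regular above an open subset $U$ of the normal integral scheme $X$. The resulting model then agrees with $Y$ above $U$.
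\end{remark}

Since the bound does not involve the characteristic, the remaining singularities are tame covers of regular schemes when the characteristic is large.

\begin{corollary}
Let $X$ be a reduced quasi-excellent $\Ff_p$-scheme of dimension $n$, with $p>2^{4n^3}$, and let $\widetilde{X}$ be as in Theorem~\ref{th:main}. Let $x\in\widetilde{X}$ be a point with infinite residue field. Then the completion of $\Oc_{\widetilde{X},x}$ is a finite extension of a power series ring, and the extension of fraction fields is contained in a Galois extension of degree prime to $p$.
\end{corollary}
\begin{proof}
The completion is a normal domain. A coefficient field and a minimal reduction of the maximal ideal give a power series subring, over which it is finite of rank $m=\mult\Oc_{\widetilde{X},x}<p$. The extension is thus separable, and its Galois closure has degree dividing $m!$.
\end{proof}

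\section{Subspaces of slow growth}
\label{sect:growth}
In this section $\kappa$ is a field of characteristic $p>0$, and $K$ is a positive integer.

\begin{proposition}
\label{prop:growth}
Let $(O,\mf)$ be a finite local $\kappa$-algebra, and $q$ a power of $p$ such that $\mf^q=0$. Let $V\subset O$ be a subspace which contains $1$ and generates the algebra $O$, and let $\Vb$ be its image in $L=O/\mf$. If $\dim_\kappa\Vb^4\le K\dim_\kappa\Vb$, then
\[
\dim_\kappa V^{(3K^2+6)q}\ge\dim_\kappa\Vb\cdot\len_O(O).
\]
\end{proposition}
\begin{proof}
The algebra $O$ and its subspaces $\mf,V$ are defined over a finitely generated subfield of $\kappa$, and descending to it changes none of the numbers in the statement. So we assume that $\kappa$ is finitely generated over $\Ff_p$. Then $[L:L^q]=[\kappa:\kappa^q]$ is finite.

The set $F=\{a^q\mid a\in O\}$ is a subfield of $O$, which maps isomorphically onto $L^q$. Let $N=3K^2+2$, let $g_1,\dots,g_N\in V$ be liftings of the elements given by Lemma~\ref{lemm:field} below, and let $E$ be the subring of $O$ generated by $\kappa$, $F$ and the $g_j$. The field $\kappa L^q$ contains the separable closure of $\kappa$ in $L$, hence $EV^2\to L$ is surjective.

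Put $\nf=\mf\cap EV^3$. Then $EV^3=EV^2+\nf$. Therefore $EV^2+\nf O$ is stable under multiplication by $V$; as it contains $1$, it is equal to $O$. Substituting this equality into itself, and using $\nf^q=0$, we get
\[
O=EV^2+\nf EV^2+\dots+\nf^{q-1}EV^2\subset EV^{3q}.
\]
Since $g_j^q\in F$, the ring $E$ is contained in the $F$-span of $V^{Nq}$. Thus $V^{(N+3)q}$ contains a basis $(u_l)$ of the $F$-vector space $O$. This basis has $[L:L^q]\len_O(O)$ elements.

Choose $v_1,\dots,v_r\in V$ lifting a basis of $\Vb$. The elements $v_j^q$ of $F$ are linearly independent over $\kappa^q$. So the products $v_j^qu_l$ are linearly independent over $\kappa^q$, and they lie in $V^{(N+4)q}$. We conclude by dividing their number by $[\kappa:\kappa^q]$.
\end{proof}

\begin{lemma}
\label{lemm:field}
Assume that $\kappa$ is finitely generated over $\Ff_p$. Let $L/\kappa$ be a finite field extension, and $L_s$ the separable closure of $\kappa$ in $L$. Let $V\subset L$ be a subspace which contains $1$ and generates $L$, such that $\dim_\kappa V^4\le K\dim_\kappa V$. Then there are $g_1,\dots,g_N\in V$, with $N=3K^2+2$, such that $L=L_s[g_1,\dots,g_N]V^2$.
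\end{lemma}
\begin{proof}
If $\kappa$ is finite then $L=L_s$, so we assume that $\kappa$ is infinite. Let $\kappa'$ be the compositum of $\overline{\Ff}_p$ and a Galois closure of $L_s/\kappa$. Then $L\otimes_\kappa\kappa'$ is the product of the fields $L_i=L\otimes_{L_s}\kappa'$, taken over the $\kappa$-embeddings $L_s\to\kappa'$, and each $L_i$ is purely inseparable over $\kappa'$. Let $V_i$ be the image of $V\otimes_\kappa\kappa'$ in $L_i$.

For a subspace $A\subset L$, consider the elements of $A\otimes_\kappa\kappa'$ whose components of index $<i$ vanish, and let $A_{(i)}$ be their image in $L_i$. We have $\dim_\kappa A=\sum_i\dim_{\kappa'}A_{(i)}$, and $V_{(i)}V_i^3\subset(V^4)_{(i)}$. Hence we can fix an index $i$ such that
\begin{equation}
\label{eq:component}
0\ne V_{(i)}\subset V_i\quad\text{and}\quad\dim_{\kappa'}V_{(i)}V_i^3\le K\dim_{\kappa'}V_{(i)}.
\end{equation}

We now construct a valuation on $L_i$. This field is finitely generated over $\overline{\Ff}_p$, and is generated by $\kappa'\cup V_i$. Choose $\xi_1,\dots,\xi_d\in\kappa'\cup V_i$ whose differentials form a basis of $\Omega_{L_i/\overline{\Ff}_p}$. They define an \'etale morphism from a model of $L_i$ to the affine space. After subtracting elements of $\overline{\Ff}_p$, they are regular parameters at a closed point of this model, and still lie in $\kappa'\cup V_i$. Taking the lexicographically smallest exponent in the expansion in $\overline{\Ff}_p[[\xi_1,\dots,\xi_d]]$ gives a surjective valuation $v\colon L_i^\times\to\Zz^d$.

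Let $G=\Zz^d/v(\kappa'^\times)$. For a $\kappa'$-subspace $A\subset L_i$, we denote by $[A]$ the image of $A-\{0\}$ in $G$. By construction $[V_i]$ generates $G$. Choose a power $Q$ of $p$ such that $L_i^Q\subset\kappa'$. We have $[L_i:\kappa']\ge|G|$ and $[\kappa':L_i^Q]\ge[v(\kappa'^\times):Q\Zz^d]$. The product of the left hand sides and that of the right hand sides are both $Q^d$, hence $[L_i:\kappa']=|G|$.

It follows that $L_i$ has a basis $(e_\gamma)_{\gamma\in G}$ over $\kappa'$, where $e_\gamma$ has class $\gamma$. An element of class $\gamma$ has a non-zero coordinate on $e_\gamma$. We deduce that
\[
|[A]|=\dim_{\kappa'}A
\]
for every subspace $A$. Indeed elements of distinct classes are independent. Conversely, if $\gamma\in[A]$, the vanishing of the coordinate on $e_\gamma$ defines a hyperplane $A'\subset A$ with $\gamma\notin[A']$, and we use induction on the dimension.

By \eqref{eq:component}, Lemma~\ref{lemm:group} below applies to $\Sigma=[V_i]$ and $D=[V_{(i)}]$. It provides $g_1,\dots,g_N\in V_i$ such that $[\kappa'[g_1,\dots,g_N]V_i^2]=G$, that is,
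\[
\kappa'[g_1,\dots,g_N]V_i^2=L_i.
\]
This equality defines a non-empty Zariski open subset of $(V\otimes_\kappa\kappa')^{\oplus N}$. As $\kappa$ is infinite, it holds for some $g_1,\dots,g_N\in V$. It is then the base change along $L_s\to\kappa'$ of the required equality.
\end{proof}

\begin{lemma}
\label{lemm:group}
Let $\Sigma$ be a generating subset of a finite abelian group $G$, with $0\in\Sigma$. Assume that $|D+3\Sigma|\le K|D|$ for some non-empty $D\subset\Sigma$. Then $G=\langle T'\rangle+2\Sigma$ for some $T'\subset\Sigma$ with $|T'|\le3K^2+2$.
\end{lemma}
\begin{proof}
Since $|D+D|\le K|D|$, there is $x\in2\Sigma$ such that $D_0=D\cap(x-D)$ has at least $|D|/K$ elements. We have $-D_0=D_0-x$, so that the set $A=D_0-D_0$ equals $2D_0-x$.

Let $T\subset\Sigma+A$ be maximal such that the sets $\tau+D_0$, for $\tau\in T$, are pairwise disjoint. These sets lie in $D+3\Sigma-x$, hence $|T|\le K^2$. By maximality, $\Sigma+A\subset T+A$. So $\langle T\rangle+A$ is stable under translation by $\Sigma$, and is therefore equal to $G$.

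Finally $T\subset3\Sigma-x$ and $x\in2\Sigma$, so that $T\cup\{x\}\subset\langle T'\rangle$ for a set $T'$ as in the statement. We conclude since $A\subset2\Sigma-x$.
\end{proof}

\section{An inequality of Lech type}
\label{sect:lech}
In this section, a \emph{graded ring} is a ring $B=\bigoplus_{j\ge0}B_j$, finitely generated over a complete noetherian local ring $B_0$. Modules are graded, ideals are homogeneous, and lengths are taken over $B_0$.

The inequality concerns ideals of large colength in large degrees. In order to discard error terms, we work with sequences of ideals. We fix a non-principal ultrafilter $\omega$ on the positive integers, and integers $b_i\ge2^i$.

\begin{definition}
A \emph{family} of $B$-modules is a sequence $M=(M^{(i)})_{i\ge1}$; operations on families are performed termwise. Let $\rho$ be a positive integer. The family is \emph{$\rho$-bounded} if for every $\delta\ge0$ there is a constant $a$ such that, for all large $i$,
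\[
\len M^{(i)}_j\le ab_i\quad\text{whenever}\quad\rho(i^2+i)-\delta\le j\le\rho(i^2+2i)+\delta.
\]
In this case we define a non-negative real number by
\[
\ell_\rho(M)=\lim_\omega\ \frac{1}{ib_i}\sum_{\rho(i^2+i)\le j<\rho(i^2+2i)}\len M^{(i)}_j.
\]
A family $\Jf$ of ideals is \emph{bounded} if $B/\Jf$ is $1$-bounded, and we then put $\lambda(\Jf)=\ell_1(B/\Jf)$.
\end{definition}

The $\rho$-bounded families are stable under subquotients, extensions, and shifts of the grading by an integer independent of $i$. The function $\ell_\rho$ is additive in exact sequences, and invariant under such shifts. In particular, if $g\in B$ is homogeneous, it takes the same value on the kernel and on the cokernel of multiplication by $g$ on $M$. Using kernels for submodules and cokernels for quotients, we obtain
\begin{equation}
\label{eq:sub}
\ell_\rho(M'/gM')\le\ell_\rho(M/gM)\quad\text{for every subquotient $M'$ of $M$.}
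\end{equation}

We start with polynomial rings, where we follow Lech's reduction to monomials.

\begin{lemma}
\label{lemm:poly}
Let $A$ be a complete regular local ring, and $P=A[x_1,\dots,x_m]$, where the variables have positive degrees.
\begin{enumerate}[label=(\roman*),ref=(\roman*)]
\item\label{poly:power} If $\Lf$ is a bounded family of ideals of $P$, then $P/\Lf^k$ is $k$-bounded for every $k\ge1$, and $\ell_k(P/\Lf^k)\le k^{\dim A+m}\lambda(\Lf)$.
\item\label{poly:mac} If all variables have degree one, then for every ideal $I$ and every $j\geq1$ we have $\len(P/I)_{j+1}\le(1+m/j)\len(P/I)_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Filtering by the powers of the maximal ideal of $A$, we have $\gr P=\kappa[t_1,\dots,t_a,x_1,\dots,x_m]$, where $a=\dim A$ and $\kappa$ is the residue field. Fix a monomial order, and attach to a non-zero homogeneous element of $P$ the leading monomial of its initial form. This operation is multiplicative. Call a monomial \emph{standard} for an ideal $I$ if it is not attached to any element of $I$. Then $\len(P/I)_j$ is the number of standard monomials of degree $j$, the $t_l$ having degree zero.

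Every monomial is uniquely of the form $u^kw$, where $u$ is a monomial, and $w$ is one of the $k^{a+m}$ monomials whose exponents are all $<k$. If $u^kw$ is standard for $I^k$, then $u$ is standard for $I$. As the degree of $w$ is bounded, this gives \ref{poly:power}. For \ref{poly:mac}, we fix the exponents of the $t_l$, and apply Lemma~\ref{lemm:stair}~\ref{stair:mac} to those of the $x_l$.
\end{proof}

Let $k\ge1$. Any graded ring $B$ is a quotient of a ring $P$ as above, and $B/\Jf^k$ is a quotient of $B/\Jf^{2k}$. So for a bounded family $\Jf$ of ideals of $B$, the number
\[
\psi_k(\Jf)=\ell_{2k}(B/\Jf^k)
\]
is defined, and satisfies $\psi_k(\Jf)\le D\lambda(\Jf)$ for a constant $D$ depending only on $B$ and $k$. Our aim is to control this constant.

\begin{proposition}
\label{prop:lech}
Let $(R,\mf)$ be a complete local domain of dimension $n$, and $\af$ a non-zero ideal. Let $S=\bigoplus_j\af^j$, and assume that $W=\Proj S$ has multiplicity $\le e$ at every point outside of the closed fibre. There is an integer $k_0$, depending only on $W\to\Spec R$, such that for $k\ge k_0$ and every bounded family $\Jf$ of ideals of $S$,
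\[
\psi_k(\Jf)\le2^{2n+3}(n+1)!\,e\,k^{n+1}\lambda(\Jf).
\]
\end{proposition}

We will use the following notation. Given a homogeneous $g\in B$, we write $\err(g)$ for any quantity whose absolute value is at most $D\lambda(\Jf+gB)$, with $D$ independent of the bounded family $\Jf$ under consideration. Such an estimate remains true when $g$ is replaced by a multiple. Note that
\[
\ell_{2k}(B/(\Jf^k+gB))\le\psi_k(\Jf+gB)=\err(g).
\]
In view of \eqref{eq:sub}, this has the following consequence.
\begin{enumerate}[label=(E),ref=(E)]
\item\label{E} Let $M$ be a fixed finitely generated $B$-module. If a subquotient of $M/\Jf M$ is killed by a fixed power of $g$, then the value of $\ell_1$ on it is $\err(g)$. The same holds for $M/\Jf^kM$ and $\ell_{2k}$.
\end{enumerate}

\begin{lemma}
\label{lemm:domain}
Let $R,S,n$ be as in Proposition~\ref{prop:lech}, and $k\ge1$. Let $B=S/\pfr$, where $\pfr$ is a homogeneous prime not containing $S_1$. Let $\tau$ be the transcendence degree of $B$ over $B_0$, and $d=\dim B_0+\tau$. Then there is a non-zero homogeneous $g\in B$ such that, for all bounded families $\Kf$ of ideals of $B$,
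\[
\psi_k(\Kf)\le2^{d+n+1}(n+1)!\,k^d\lambda(\Kf)+\err(g).
\]
\end{lemma}
\begin{proof}
We first enlarge $B$. There is a finite purely inseparable extension $E$ of $\Frac B_0$ such that the compositum $E\cdot\Frac B$ is separable over $E$ \cite[Tag 04KM]{Stacks}; in characteristic zero $E=\Frac B_0$. Let $B_0'\subset E$ be a finite $B_0$-algebra with fraction field $E$. It is a complete local domain. The ring $B'=(B\otimes_{B_0}B_0')_{\mathrm{red}}$ is a graded domain, finite over $B$, with fraction field $E\cdot\Frac B$.

It suffices to prove the inequality for $B'$. Indeed, let $u$ be the rank of the $B$-module $B'$. There are a graded free $B$-module of rank $u$, and homogeneous maps between it and $B'$ in both directions, whose composites are multiplication by a non-zero $g\in B$. Tensoring with $B/\Kf$ or $B/\Kf^k$, we get maps whose kernels and cokernels are killed by $g$. So by \ref{E}, with lengths taken over $B_0$,
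\[
\lambda(\Kf B')=u\lambda(\Kf)+\err(g),\qquad\psi_k(\Kf B')=u\psi_k(\Kf)+\err(g).
\]
Taking lengths over $B_0'$ divides both left hand sides by the same integer. Finally, any non-zero homogeneous $g'\in B'$ divides a non-zero homogeneous $g\in B$, and then $\lambda(\Kf B'+g'B')=\err(g)$.

Next we choose a presentation of $B'$. There is a complete regular local subring $A\subset B_0'$ with the same residue field, such that $B_0'$ is finite over $A$ and $E$ is separable over $\Frac A$. This is Cohen's structure theorem if $E$ has characteristic zero, and the Cohen--Gabber theorem \cite[Expos\'e~IV, Th\'eor\`eme~2.1.1]{ILO} otherwise. Then $\Frac B'$ is separable over $\Frac A$, and is generated by $B_1'$ over $E$. So it has a separating transcendence basis $x_1,\dots,x_\tau\in B_1'$, where $\tau\ge1$. Put $P_0=A[x_1,\dots,x_\tau]$.

Since $\dim S/\mf S\le n$, the ring $S$ is finite over an $R$-subalgebra generated by $n$ homogeneous elements of positive degree. Let $y_1,\dots,y_n$ be their images in $B'$. The extension $\Frac B'/\Frac P_0$ is obtained by adjoining $x_1$ to the finite separable extension formed by the homogeneous fractions of degree zero. Clearing the denominator of a primitive element of the latter, we find a homogeneous $y_{n+1}\in B'$ of positive degree which generates $\Frac B'$ over $\Frac P_0$. Thus
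\[
P=P_0[Y_1,\dots,Y_{n+1}]\to B',\qquad Y_l\mapsto y_l,
\]
is a finite graded morphism, whose image contains $g_0B'$ for some non-zero homogeneous $g_0\in B'$.

The kernel of $P_0[Y_l]\to B'$ is a homogeneous prime of height one in a factorial ring. It is therefore generated by a homogeneous polynomial $F_l$, and $F_l'(y_l)\ne0$ by separability. We set $\ff=(F_1,\dots,F_{n+1})\subset P$ and $g=g_0\prod_lF_l'(y_l)^k$.

Now let $\Kf$ be a bounded family of ideals of $B'$, and $\Lf$ its inverse image in $P$. Then $\Lf$ is bounded, and $\lambda(\Lf)\le\lambda(\Kf)$. For $\alpha\in\Nn^{n+1}$, let $\partial^{(\alpha)}$ be the Hasse derivative of $P$ with respect to the $Y_l$. For $0\le j\le k$, consider the map
\[
\varphi_j\colon\ff^j\to\bigoplus_{|\alpha|=j}B'/\Kf^k,\qquad a\mapsto(\partial^{(\alpha)}a)_\alpha,
\]
which is graded if we shift the summands. Let $a\in P$ and $|\alpha|=|\beta|=j$. By the Leibniz rule, the image of $\partial^{(\alpha)}(aF^\beta)$ in $B'$ is $a\prod_lF_l'(y_l)^{\beta_l}$ if $\alpha=\beta$, and is zero otherwise. So $\varphi_j$ is $P$-linear, it vanishes on $\ff^{j+1}$, and its image contains $g$ times the target. It also vanishes on $\ff^j\cap\Lf^{2k}$, because $\partial^{(\alpha)}\Lf^{2k}\subset\Lf^{2k-j}\subset\Lf^k$.

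The images of $\varphi_0,\dots,\varphi_k$ are thus quotients of distinct graded pieces of $P/\Lf^{2k}$ for the $\ff$-adic filtration. Using \ref{E} and Lemma~\ref{lemm:poly}, we obtain
\[
\binom{k+n+1}{n+1}\psi_k(\Kf)\le\ell_{2k}(P/\Lf^{2k})+\err(g)\le(2k)^{d+n+1}\lambda(\Kf)+\err(g).
\]
We conclude since the binomial coefficient is at least $k^{n+1}/(n+1)!$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lech}]
By \ref{M:strata}, we may choose $k_0$ so that Lemma~\ref{lemm:stair}~\ref{stair:box} holds for all local rings of $W$. Fix $k\ge k_0$, and write $\psi=\psi_k$ and $C=2^{2n+3}(n+1)!\,e\,k^{n+1}$. Assume that the inequality $\psi\le C\lambda$ fails. Let $\bfr$ be maximal among the ideals of $S$ contained in all the members of some bounded family for which it fails. Then $\bfr\ne S$. Let $\pfr$ be a minimal prime of $\bfr$, and $B=S/\pfr$.

We claim that there is a homogeneous $g\in S-\pfr$ such that
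\begin{equation}
\label{eq:generic}
\psi(\Jf)\le C\lambda(\Jf)+\err(g)\quad\text{for all bounded families $\Jf$ containing $\bfr$.}
\end{equation}

Let $z_1,\dots,z_s$ be homogeneous generators of $\pfr$. We order $\Nn^s$ by total degree, and then lexicographically. Let $Z_{\ge\alpha}$, resp.\ $Z_{>\alpha}$, be the ideal generated by the $z^\beta$ with $\beta\ge\alpha$, resp.\ $\beta>\alpha$. Then $Z_{\ge\alpha}/Z_{>\alpha}$ is a cyclic $B$-module. The set $\Delta$ of those $\alpha$ for which this module is not torsion is a staircase, and its Hilbert function is that of $S_{\pfr}$.

Choose an integer $m\geq1$ and a homogeneous $g\notin\pfr$ such that $g\pfr^m\subset\bfr$. Replacing $g$ by a multiple, we assume that it kills $Z_{\ge\beta}/Z_{>\beta}$ for all $\beta\notin\Delta$ with $|\beta|<km$.

For an ideal $I$ of $S$, let $c_\alpha(I)\subset B$ be the annihilator of the class of $z^\alpha$ in $S/(I+Z_{>\alpha})$. Up to shifts, the modules $B/c_\alpha(I)$ are the successive quotients of the filtration of $S/I$ by the images of the $Z_{\ge\alpha}$. As the order is compatible with addition, we have $c_\alpha(I)c_\beta(I')\subset c_{\alpha+\beta}(II')$. In particular
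\begin{equation}
\label{eq:slices}
c_\alpha(\Jf)^k\subset c_{k\alpha+\nu}(\Jf^k)\quad\text{for all }\alpha,\nu\in\Nn^s.
\end{equation}
If $\Jf$ contains $\bfr$, the image of $\pfr^{km}$ in $S/\Jf^k$ is killed by $g^k$. Hence by \ref{E},
\begin{equation}
\label{eq:sum}
\psi(\Jf)=\sum_{\beta\in\Delta,\ |\beta|<km}\ell_{2k}(B/c_\beta(\Jf^k))+\err(g).
\end{equation}

If $\pfr$ contains $\mf$ or $S_1$, then $\len B_j$ is bounded by a polynomial in $j$ for $j\geq1$. Since $b_i\ge2^i$, all terms of the sum vanish, and \eqref{eq:generic} holds.

Otherwise $\pfr$ defines a point $w\in W$ outside of the closed fibre. The ring $S_{\pfr}$ has the same Hilbert function as $\Oc_{W,w}$. Let $c=\dim\Oc_{W,w}$, and let $d,\tau$ be as in Lemma~\ref{lemm:domain}. The dimension formula gives $c+\tau-1\le\dim R_{\pfr\cap R}$, so that $c+d\le n+1$. Write each $\beta$ in \eqref{eq:sum} as $k\alpha+\nu$, where the coordinates of $\nu$ are $<k$. Then $|\alpha|<m$ and $\nu\in\Delta$, so there are at most $2ek^c$ possibilities for $\nu$. We multiply $g$ by a lifting of the element given by Lemma~\ref{lemm:domain}, and apply that lemma to the families $c_\alpha(\Jf)$. By \eqref{eq:sub} we have $\lambda(c_\alpha(\Jf)+gB)\le\lambda(\Jf+gS)$, so that the resulting error terms are error terms for $\Jf$. Using \eqref{eq:slices}, we get
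\begin{align*}
\psi(\Jf)&\le2ek^c\sum_{|\alpha|<m}\psi(c_\alpha(\Jf))+\err(g)\\
&\le2ek^c\cdot2^{d+n+1}(n+1)!\,k^d\sum_{|\alpha|<m}\lambda(c_\alpha(\Jf))+\err(g)\\
&\le C\lambda(\Jf)+\err(g).
\end{align*}
This proves \eqref{eq:generic}.

It remains to remove the error term. Let $\Jf$ be a bounded family containing $\bfr$. The numbers $\theta_a=\lambda(\Jf+g^aS)$, for $a\ge1$, form a non-decreasing sequence bounded by $\lambda(\Jf)$, which therefore converges. For an ideal $I$ and a homogeneous element $y$, we have an exact sequence, up to a shift,
\[
0\to S/(I:y)\xrightarrow{\ y\ }S/I\to S/(I+yS)\to0.
\]
It shows that the family $(\Jf:g^a)$ is bounded, and that
\[
\lambda(\Jf:g^a)=\lambda(\Jf)-\theta_a,\qquad\lambda((\Jf:g^a)+gS)=\theta_{a+1}-\theta_a.
\]
We have $(\Jf:g^a)^k\subset(\Jf^k:g^{ka})$ and $(\Jf+g^{ka}S)^k\subset\Jf^k+g^{ka}S$, so that the same sequence gives
\[
\psi(\Jf)\le\psi(\Jf:g^a)+\psi(\Jf+g^{ka}S).
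\]
We bound the first term by \eqref{eq:generic}. The second is at most $C\theta_{ka}$ by maximality of $\bfr$, since $g^{ka}\notin\bfr$. Thus, for a constant $D$ independent of $a$,
\[
\psi(\Jf)\le C\lambda(\Jf)+C(\theta_{ka}-\theta_a)+D(\theta_{a+1}-\theta_a).
\]
Letting $a\to\infty$ yields $\psi(\Jf)\le C\lambda(\Jf)$. This contradicts the choice of $\bfr$.
\end{proof}

\section{Albanese's procedure}
\label{sect:albanese}
We now prove Proposition~\ref{prop:local}. The morphism $W\to\Spec R$, being projective and birational, is the blow-up along a non-zero ideal $\af$. The morphism from $R$ to its completion is regular, so base change along it preserves multiplicities by \ref{M:flat}. It does not change the closed subschemes of $W$ supported in the closed fibre. We may thus assume that $R$ is a complete local domain. We denote by $\kappa$ its residue field, and by $p$ the characteristic of $\kappa$.

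We may take $e$ to be an integer, and we fix the constants
\[
e_0=2^{8n^2}e,\qquad K=4^{n+1},\qquad t=4K^2\ge3K^2+6,\qquad\Gamma=\frac{e_0}{n!\,(2t)^n}.
\]
We have $(2t)^n=2^{4n^2+7n}$ and $n!\,(n+1)!\le2^{n^2}$. Since $5n^2+9n+3<8n^2$ for $n\ge4$, it follows that
\begin{equation}
\label{eq:Gamma}
\Gamma>2^{2n+3}(n+1)!\,e.
\end{equation}
Let $q$ be a power of $p$ such that $q\ge2e_0$ and $q\ge k_0$, where $k_0$ is given by Proposition~\ref{prop:lech}. Let $H$ be an integer such that $2^H\ge e_0q^n$. For $0\le h\le H$, we put $k(h)=4^htq$.

The next lemma describes one step of the procedure, the projection from a point.

\begin{lemma}
\label{lemm:step}
Let $J$ be a non-zero ideal of $R$. Assume that the blow-up of $\Spec R$ along $J\af$ has a point of multiplicity $\ge e_0$. Then there are an ideal $J'\subsetneq J$, with $J/J'$ of finite length, and an index $h\in\{0,\dots,H\}$, such that for $k=k(h)$ and all $m\ge k$,
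\[
\len(J^k\af^m/J'^k\af^m)\ge2^h\,\Gamma\,k^n\len(J/J').
\]
\end{lemma}
\begin{proof}
By \ref{M:nagata}, we may assume that the point is closed. Its local ring $(O,\mf)$ has dimension $n$, and its residue field $L$ is finite over $\kappa$. The ideals $JO$ and $\af O$ are invertible, say generated by $f\in J$ and $a\in\af$. Consider the $R$-submodule $V=(fa)^{-1}J\af$ of $O$. It contains $1$ and $f^{-1}J$, and $O$ is a localisation of $R[V]$ at a maximal ideal. Let $\Vb$ be the image of $V$ in $L$, and $r=\dim_\kappa\Vb$. We set
\[
J'=\{u\in J\mid u/f\in\mf\},\qquad\jf=(V\cap\mf)O.
\]
Then $1\le\len(J/J')\le r$.

Let $m\ge k\ge q$. Division by $f^ka^m$ gives a map $J^k\af^m\to O/\jf^k$. It vanishes on $J'^k\af^m$, and its image contains that of $V^k$. So it suffices to bound from below the length $\gamma_k$ over $R$ of the image of $V^k$ in $O/\jf^k$.

As $O$ need not contain a field, we pass to $O^*=\gr_{\jf}O$. This is a $\kappa$-algebra, because $\jf$ contains the maximal ideal of $R$. Let $\mf^*$ be its homogeneous maximal ideal. Let $V^*\subset O^*$ be the direct sum of the image of $V$ in $O/\jf$ and the image of $V\cap\mf$ in $\jf/\jf^2$. Then $O'=O^*/(\mf^*)^q$ is a finite local $\kappa$-algebra with residue field $L$. It is generated by the image $V'$ of $V^*$, and the image of $V'$ in $L$ is $\Vb$.

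A product of $k$ homogeneous elements of $V^*$, exactly $j$ of which have degree one, is the class of an element of $V^k\cap\jf^j$. Since the elements of $O^*$ of degree $\ge k$ vanish in $O'$, we obtain
\[
\gamma_k\ge\dim_\kappa V'^k.
\]
Moreover $\gr_{\jf}(O/\mf^q)$ is a quotient of $O'$. Hence by Lemma~\ref{lemm:stair}~\ref{stair:low},
\[
\len_{O'}(O')\ge\len_O(O/\mf^q)\ge e_0(q/2)^n/n!=\Gamma\,(tq)^n.
\]

Let $h$ be the smallest integer in $\{0,\dots,H-1\}$ such that $\dim_\kappa\Vb^{4^{h+1}}\le K\dim_\kappa\Vb^{4^h}$, and let $h=H$ if there is none. In both cases $\dim_\kappa\Vb^{4^h}\ge K^hr$. Put $k=k(h)$. If $h<H$, we apply Proposition~\ref{prop:growth} to the subspace $V'^{4^h}$ of $O'$, and find
\[
\gamma_k\ge K^hr\,\Gamma\,(tq)^n=4^h\,\Gamma\,k^nr.
\]
If $h=H$, we use $2^H\ge e_0q^n\ge\Gamma\,(tq)^n$, and find
\[
\gamma_k\ge K^Hr=4^H(tq)^{-n}k^nr\ge2^H\,\Gamma\,k^nr.\qedhere
\]
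\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $N\ge1$, and let $J\subset\af^N$ be an ideal with $\af^N/J$ of finite length. The blow-up of $\Spec R$ along $J\af$ is the blow-up of $W$ along the ideal $(J\Oc_W)(\af\Oc_W)^{-N}$, whose zero locus lies in the closed fibre. So it suffices to find $N$ and $J$ such that this blow-up has no point of multiplicity $\ge e_0$.

Assume that this is impossible. For every $i\ge1$, we can then apply Lemma~\ref{lemm:step} indefinitely, starting from $\af^{i^2}$. We stop at an ideal $J_i$ such that
\[
b_i=\len(\af^{i^2}/J_i)\ge2^i.
\]
We use these integers $b_i$ in Section~\ref{sect:lech}. Let $b_{i,h}$ be the part of $b_i$ coming from the steps of index $h$, and $\beta_h=\lim_\omega b_{i,h}/b_i$. Then $\beta_0+\dots+\beta_H=1$.

Let $\Jf$ be the family of ideals of $S=\bigoplus_j\af^j$ whose $i$-th member is generated by $J_i\subset S_{i^2}$. If $\af$ has $s$ generators, Lemma~\ref{lemm:poly}~\ref{poly:mac} gives, for $i^2\le j\le i^2+3i$,
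\[
\len(S/\Jf^{(i)})_j\le(1+s/i^2)^{3i}\,b_i.
\]
The factor tends to $1$ as $i\to\infty$. Thus $\Jf$ is bounded, and $\lambda(\Jf)\le1$.

Fix $h$, and let $k=k(h)$. For $j\ge ki^2+k$, the component of degree $j$ of $S/(\Jf^{(i)})^k$ is $\af^j/J_i^k\af^{j-ki^2}$. We filter it using the successive ideals of the procedure, and keep only the steps of index $h$. By Lemma~\ref{lemm:step}, its length is at least $2^h\,\Gamma\,k^nb_{i,h}$. This applies to each of the $2ki$ degrees occurring in the definition of $\ell_{2k}$. Together with Proposition~\ref{prop:lech} and \eqref{eq:Gamma}, we obtain
\[
2^{h+1}\,\Gamma\,k^{n+1}\beta_h\le\psi_k(\Jf)\le2^{2n+3}(n+1)!\,e\,k^{n+1}<\Gamma\,k^{n+1}.
\]
Hence $\beta_h<2^{-h-1}$ for every $h$, which contradicts $\beta_0+\dots+\beta_H=1$.
\end{proof}

\begin{thebibliography}{HMQS20}

\bibitem[Abh66]{Abh}
Shreeram~S. Abhyankar.
\newblock {\em Resolution of singularities of embedded algebraic surfaces}.
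\newblock Academic Press, New York, 1966.

\bibitem[Alb24]{Alb}
Giacomo Albanese.
\newblock Trasformazione birazionale di una superficie algebrica qualunque in un'altra priva di punti multipli.
\newblock {\em Rend. Circ. Mat. Palermo}, 48:321--332, 1924.

\bibitem[BCZ18]{BCZ}
Christine Bachoc, Alain Couvreur, and Gilles Z\'emor.
\newblock Towards a function field version of {F}reiman's theorem.
\newblock {\em Algebr. Comb.}, 1(4):501--521, 2018.

\bibitem[Ben70]{Ben}
Bruce~M. Bennett.
\newblock On the characteristic functions of a local ring.
\newblock {\em Ann. of Math. (2)}, 91:25--87, 1970.

\bibitem[CD26]{CD}
Xuyang Chen and Honghui Ding.
\newblock Comparison of {L}azard ring and diagonal of algebraic cobordism.
\newblock arXiv:2612.15456, 2026.

\bibitem[CL26]{CL}
Hong-Ge Chen and Fei Liu.
\newblock Asymptotic {L}ech bounds and {B}ertini flags.
\newblock arXiv:2610.17784, 2026.

\bibitem[CP08]{CP08}
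Vincent Cossart and Olivier Piltant.
\newblock Resolution of singularities of threefolds in positive characteristic. {I}.
\newblock {\em J. Algebra}, 320(3):1051--1082, 2008.

\bibitem[CP19]{CP19}
Vincent Cossart and Olivier Piltant.
\newblock Resolution of singularities of arithmetical threefolds.
\newblock {\em J. Algebra}, 529:268--535, 2019.

\bibitem[EGA]{EGA}
Alexander Grothendieck.
\newblock \'El\'ements de g\'eom\'etrie alg\'ebrique. {II}, {IV}$_2$.
\newblock {\em Inst. Hautes \'Etudes Sci. Publ. Math.}, (8), 1961; (24), 1965.

\bibitem[Hau13]{Hau}
Olivier Haution.
\newblock Detection by regular schemes in degree two.
\newblock arXiv:1307.5628, 2013.

\bibitem[Hir64]{Hir}
Heisuke Hironaka.
\newblock Resolution of singularities of an algebraic variety over a field of characteristic zero. {I}, {II}.
\newblock {\em Ann. of Math. (2)}, 79:109--203, 205--326, 1964.

\bibitem[HMQS20]{HMQS}
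Craig Huneke, Linquan Ma, Pham~Hung Quy, and Ilya Smirnov.
\newblock Asymptotic {L}ech's inequality.
\newblock {\em Adv. Math.}, 372:107296, 2020.

\bibitem[ILO14]{ILO}
Luc Illusie, Yves Laszlo, and Fabrice Orgogozo, editors.
\newblock {\em Travaux de {G}abber sur l'uniformisation locale et la cohomologie \'etale des sch\'emas quasi-excellents}.
\newblock Ast\'erisque 363--364, 2014.

\bibitem[Kol07]{Kol}
J\'anos Koll\'ar.
\newblock {\em Lectures on resolution of singularities}.
\newblock Annals of Mathematics Studies 166. Princeton University Press, 2007.

\bibitem[KW21]{KW}
J\'anos Koll\'ar and Jakub Witaszek.
\newblock Resolution and alteration with ample exceptional divisor.
\newblock arXiv:2102.03162, 2021.

\bibitem[Lec60]{Lec}
Christer Lech.
\newblock Note on multiplicities of ideals.
\newblock {\em Ark. Mat.}, 4:63--86, 1960.

\bibitem[Mac01]{Mac}
Diane Maclagan.
\newblock Antichains of monomial ideals are finite.
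\newblock {\em Proc. Amer. Math. Soc.}, 129(6):1609--1615, 2001.

\bibitem[Mum77]{Mum}
David Mumford.
\newblock Stability of projective varieties.
\newblock {\em Enseign. Math. (2)}, 23:39--110, 1977.

\bibitem[Nag62]{Nag}
Masayoshi Nagata.
\newblock {\em Local rings}.
\newblock Interscience, New York, 1962.

\bibitem[PS26]{PS}
Alexander Perry and Stefan Schreieder.
\newblock Resolution of singularities in large characteristic.
\newblock In {\em Report on the first {J}ane {S}treet {M}ath+{AI} {W}orkshop}, arXiv:2612.50916.

\bibitem[Ruz99]{Ruz}
Imre~Z. Ruzsa.
\newblock An analog of {F}reiman's theorem in groups.
\newblock {\em Ast\'erisque}, 258:323--326, 1999.

\bibitem[Stacks]{Stacks}
The {Stacks Project Authors}.
\newblock {\em The {S}tacks project}.
\newblock \url{https://stacks.math.columbia.edu}.

\bibitem[Tem08]{Tem}
Michael Temkin.
\newblock Desingularization of quasi-excellent schemes in characteristic zero.
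\newblock {\em Adv. Math.}, 219(2):488--522, 2008.

\end{thebibliography}

\end{document}
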